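\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cm}{\mathscr C}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathscr F}
\newcommand{\No}{N_{\mathrm o}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Convergence and oscillation of the global branch\\ of rotating vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

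\begin{document}
\maketitle

\begin{abstract}
Hassainia, Masmoudi and Wheeler constructed global curves of $m$-fold symmetric rotating vortex patches and conjectured that they converge to patches with $90^\circ$ corners. We prove this for all sufficiently large $m$. The entire curve converges to a single limit, with no passage to subsequences. We also show that the angular velocity crosses its limiting value infinitely many times, so that infinitely many different analytic patches rotate at the same speed. Both results rest on a description of the kernel of the linearized problem at a patch with corners, which also shows that there are only finitely many such patches in a natural class.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

A bounded simply connected domain $D\subset\C$ is a \emph{rotating vortex patch} with angular velocity $\Omega$ if there is a relative stream function $\Psi\in C^1(\C)$ with
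\begin{equation}\label{eq:Psi}
 \Delta\Psi=1_D-2\Omega,\qquad
 \nabla\big(\Psi+\tfrac12\Omega|z|^2\big)\to0\ \text{ as }|z|\to\infty,\qquad
 \Psi=0\ \text{ on }\partial D .
\end{equation}
The vorticity $1_D$, turning rigidly at rate $\Omega$, then solves the two-dimensional Euler equations. Every patch in this paper is bounded by a polar graph $r=R(\theta)$, where $R$ is even, $2\pi/m$-periodic and nonincreasing on $[0,\pi/m]$. We use the scaling symmetry to fix $R(0)=1$.

For each $m\ge2$, Hassainia, Masmoudi and Wheeler \cite[Theorem~1.1 and Proposition~5.7]{hmw} constructed a curve $\cm=\{(R_s,\Omega_s):s\ge0\}$ of such patches, continuous in $C^1\times\R$ and starting at the unit disk. For $s>0$ the function $R_s$ is analytic, $R_s'<0$ on $(0,\pi/m)$, and
\begin{equation}\label{eq:hmw}
 \min_{\partial D_s}\partial_r\Psi_s>0,\qquad
 \lim_{s\to\infty}\ \min_{\partial D_s}\partial_r\Psi_s=0 .
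\end{equation}
(Their normalization has $1\le R_s(0)\le4$, so rescaling does not affect \eqref{eq:hmw}.) These are the only facts about $\cm$ that we use. Conjecture~1.3 of \cite{hmw} asserts that the patches on $\cm$ tend to a patch with right-angled corners. Our main theorem proves this for large $m$ and describes how the limit is approached.

\begin{theorem}\label{thm:main}
There is an integer $m_0$ such that, for every $m\ge m_0$, there is a rotating patch $(R_*,\Omega_*)$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item {\rm(Convergence)} As $s\to\infty$, we have $\Omega_s\to\Omega_*$ and $R_s\to R_*$ uniformly.
\item {\rm(Corners)} $R_*\in C^1[0,2\pi/m]$, $R_*'<0$ on $(0,\pi/m)$, and $R_*'(0^\pm)=\mp1$. Thus the limiting boundary is $C^1$ except for exactly $m$ corners of $90^\circ$.
\item {\rm(Oscillation)} $\Omega_s-\Omega_*$ takes both signs for arbitrarily large $s$. In particular $s\mapsto\Omega_s$ has infinitely many local maxima and minima.
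\end{enumerate}
\end{theorem}

By (c) there are arbitrarily large $s$ with $\Omega_s=\Omega_*$. Together with \eqref{eq:hmw} this gives the following.

\begin{corollary}
For $m\ge m_0$ there are infinitely many pairwise non-similar $m$-fold symmetric patches, with analytic boundary and with $R'<0$ on $(0,\pi/m)$, that all have the same angular velocity.
\end{corollary}

The convergence of the whole curve comes from a finiteness theorem.

\begin{theorem}[Finitely many limiting patches]\label{thm:finite}
For $m\ge m_0$ there are only finitely many rotating patches with $R$ Lipschitz, $e^{-6/m}\le R(\pi/m)<1$ and $\nabla\Psi(1)=0$. Each of them has the properties in Theorem~\ref{thm:main}{\rm(b)}.
\end{theorem}

The threshold $m_0$ comes from a compactness argument and is not explicit. We do not prove that the finite set in Theorem~\ref{thm:finite} has only one element.

\subsection{Historical discussion}

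Noncircular patches with $m\ge3$ were found numerically by Deem and Zabusky \cite{dz}, and were constructed near the disk by Burbea \cite{burbea} and by Hmidi, Mateu and Verdera \cite{hmv}. Wu, Overman and Zabusky \cite{woz} computed limiting patches with right angles, and Overman \cite{overman} analyzed the corner formally. The global curves of \cite{hmw} reach stagnation in the sense of \eqref{eq:hmw}. Park \cite{park} showed that for large $m$ they stay within $O(1/m)$ of the disk. Wang, Zhang and Zhou \cite{wzz} proved that the singular points of a Lipschitz rotating patch are right-angled corners. The logarithmic behavior of the stream function at such a point is typical of unstable free boundary problems \cite{asw}.

The closest earlier result is due to Huang, Tong and Zheng \cite{htz}, who constructed patches with $90^\circ$ corners for $m\ge12$ by a fixed point argument. They leave open both the uniqueness of these patches and their relation to $\cm$. Their patches satisfy $R(\pi/m)\ge e^{-4/m}$, and so belong to the finite set in Theorem~\ref{thm:finite} when $m\ge m_0$. We use the same logarithmic coordinates as they do. They also exploit the monotonicity of the stream function divided by the depth, and Proposition~\ref{prop:key} below is a quantitative relative of that idea.

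In the computations of \cite{hmw}, which have $m\le6$ and stop short of the corner, $\Omega$ appears to decrease along $\cm$. Part (c) shows that monotonicity fails for large $m$. Repeated turning points have been observed numerically for other families of patches \cite{lfw}. For Stokes waves, oscillation of the speed was predicted by Longuet-Higgins and Fox \cite{lhf}; see \cite{bdt} for rigorous results on the critical points of that branch. The classical example of such behavior is the radial Gelfand problem \cite{jl}.

\subsection{Outline of the proof}

In Section~\ref{sec:form} we rescale so that $\mu=2/m$ becomes a parameter. The problem with $\mu=0$ describes a periodic vorticity front, and it is studied in Section~\ref{sec:flat}. The main result there is a lower bound for the velocity on the interface by the potential of a Schr\"odinger operator on the hyperbolic disk. It is proved with a Darboux transformation. Section~\ref{sec:bounds} deduces uniform bounds for small $\mu$ and the shape of the crest.

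The central step is in Section~\ref{sec:lin}. We show that at a patch with corners, the only solutions of the linearized problem at fixed $\Omega$ that are not too singular come from scaling. We send the corner to infinity by a M\"obius map $Z=Y+iX$ and test the equation with the weight $|Z|^2=X^2+Y^2$. The part with $X$ is controlled by the monotonicity of the boundary, the part with $Y$ by the bound from Section~\ref{sec:flat}, and what remains has a favorable sign. The splitting is a form of the IMS localization formula. Linear solutions that vanish at the center of symmetry are ruled out, by a different method, in \cite{fls}.

In Section~\ref{sec:conv} we conclude that the patches with corners are locally the zeros of one analytic function $\Phi$ of the angular velocity. Compactness prevents $\Phi$ from vanishing identically, and this gives finiteness and convergence. In Section~\ref{sec:osc} we evaluate $\Phi$ along $\cm$ by pairing with a solution of the adjoint problem, which oscillates infinitely often near the corner. Appendix~\ref{sec:app} verifies an elementary inequality.

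\section{Formulation and preliminaries}\label{sec:form}

\subsection{Coordinates}

Let $\T=\R/2\pi\mathbb Z$ and put
\[
 \zeta=(x,y)=(m\theta,\,m\log r)\in\T\times\R,\qquad w=e^{y+ix},\qquad
 \mu=\frac2m,\qquad c=m\big(\tfrac12-\Omega\big),\qquad U=m^2\Psi .
\]
We call $t=-y$ the depth, and write $x',y',t',w'$ for the coordinates of a second point $\zeta'$. The patch becomes $\{y<-\ell(x)\}$, where $\ell(x)=-m\log R(x/m)$ is even and $\ell(0)=0$. Its boundary is $\Gamma=\{\zeta(x)=(x,-\ell(x))\}$, and the origin is called the \emph{crest}. We set $H=\ell(\pi)$ and $\G=\{-\ell(x)<y<0\}$. Let
\[
 N(\zeta,\zeta')=\frac1{2\pi}\log\frac{|1-w'|}{|w-w'|},\qquad
 P(x,t)=\frac{\sinh t}{\cosh t-\cos x},\qquad
 \lambda(y)=\int_0^ye^{\mu v}\,dv .
\]
The first two conditions in \eqref{eq:Psi}, with $U(0)=0$, give $\Delta U=e^{\mu y}(\mu c-1_{\{y>-\ell\}})$ and
\begin{equation}\label{eq:U}
 U(\zeta)=c\lambda(y)-1_{\{y>0\}}\int_0^y\lambda(v)\,dv+\int_\G e^{\mu y'}N(\zeta,\zeta')\,d\zeta' .
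\end{equation}
We take \eqref{eq:U} as the definition of $U$ for any $\mu\in[0,1]$, any $c$, and any even Lipschitz $\ell\ge0$ with $\ell(0)=0$. The remaining condition in \eqref{eq:Psi} is $F\equiv0$, where $F(x)=U(\zeta(x))$.

Let $\kappa=U_y(0)$. Since $\Re\frac1{1-w}=\frac12(1+P(x,t))$, we have
\begin{equation}\label{eq:c}
 c=\kappa+\frac1{4\pi}\int_\G e^{\mu y}\big(1+P(x,t)\big)\,d\zeta .
\end{equation}
For $0<x,x'<\pi$ the Green function for odd data,
\[
 \No(\zeta,\zeta')=\frac1{2\pi}\log\frac{|w-\overline{w'}|}{|w-w'|}
 =\frac1{4\pi}\log\Big(1+\frac{2\sin x\sin x'}{\cosh(y-y')-\cos(x-x')}\Big),
\]
is positive. We have
\begin{equation}\label{eq:grad}
 U_x=\int_0^\pi \No(\zeta,\zeta(x'))\,(e^{-\mu\ell}\ell')(x')\,dx',\qquad
 U_y-\mu U=\kappa+\int_\T N(\zeta,\zeta(x'))\,e^{-\mu\ell(x')}\,dx' .
\end{equation}
The first formula is an integration by parts in $x'$. In the second, the two sides have the same Laplacian and the same value at the crest, are bounded as $y\to-\infty$, and are $O(y)$ as $y\to+\infty$.

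Write $u$ and $\sigma$ for the restrictions of $U_x$ and $U_y-\mu U$ to $\Gamma$, and define
\[
 \N f(x)=\int_\T N(\zeta(x),\zeta(x'))\,e^{-\mu\ell(x')}f(x')\,dx'
\]
for even $f$. Then
\begin{equation}\label{eq:diff}
 \sigma=\kappa+\N1,\qquad (e^{\mu\ell}F)'=e^{\mu\ell}(u-\sigma\ell').
\end{equation}
When $F\equiv0$ we have $\sigma=U_y=mr\Psi_r$ on $\Gamma$, and $\sigma\ell'=u$.

\begin{definition}
A triple $(\mu,c,\ell)$ is an \emph{admissible profile} if $\ell$ is Lipschitz and nondecreasing on $[0,\pi]$, $0<H\le6$, $F\equiv0$ and $\kappa\ge0$. It is \emph{singular} if $\kappa=0$.
\end{definition}

Below, $C$ denotes positive constants, $A\asymp B$ means $B/C\le A\le CB$, and
\[
 T=T(x)=\log(4\pi/x).
\]

\subsection{Two preliminary lemmas}

\begin{lemma}\label{lem:basic}
Admissible profiles satisfy $0\le\kappa\le c\le C$ and $\max\sigma\ge1/C$.
\end{lemma}

\begin{proof}
The integral $\int_\T|N|\,dx'$ is bounded for depths at most $6$. So $F(\pi)=0$ gives $c|\lambda(-H)|\le CH$, that is $c\le C$. Also $\kappa\le c$ by \eqref{eq:c}. Next, $\No\ge\sin x\sin x'/C$ on $\Gamma$. Multiplying $\sigma\ell'=u$ by $\sin x$ and integrating over $(0,\pi)$ gives the last claim.
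\end{proof}

Let $\Gamma^+$ be the part of $\Gamma$ with $0\le x\le\pi$, and for $0<\rho\le1$ set
\[
 b(\rho)=\frac1{2\pi}\int_{\Gamma^+\cap\{|\zeta|>\rho\}}\frac{e^{-\mu t}\sin x}{\cosh t-\cos x}\,dt .
\]
If $\ell$ is monotone, then $b$ is nonnegative and nonincreasing, and $b(\rho/2)-b(\rho)\le C$.

\begin{lemma}[Expansion at the crest]\label{lem:exp}
If $c$ and $\ell$ are bounded, then for $|\zeta|\le1$ and with $b=b(|\zeta|)$,
\[
 \nabla U=(0,\kappa)+b\,(x,-y)+O(|\zeta|),\qquad
 U=\kappa y+\tfrac12b\,(x^2-y^2)+O(|\zeta|^2).
\]
\end{lemma}

\begin{proof}
The first two terms of \eqref{eq:U}, and the part of the integral with $|\zeta'|\le2|\zeta|$, contribute $O(|\zeta|)$ to $\nabla U(\zeta)-\nabla U(0)$. In the rest of the integral we expand $\nabla N$ to first order at $\zeta=0$. The remainder is $O(|\zeta|^2|\zeta'|^{-3})$, which integrates to $O(|\zeta|)$. The integral of $N_{xy}(0,\zeta')$ vanishes by symmetry, and $N_{yy}=-N_{xx}$. Finally $\int_{\G\cap\{|\zeta'|>\rho\}}e^{\mu y'}N_{xx}(0,\zeta')\,d\zeta'=b(\rho)+O(1)$ by integration in $x'$, where the error comes from the circle $|\zeta'|=\rho$. Integration along a ray gives the formula for $U$.
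\end{proof}

\section{The limiting problem}\label{sec:flat}

In this section $\mu=0$. To allow for limits of profiles, we let $\Gamma^+$ be any curve from $(0,0)$ to $(\pi,-H)$ along which $x$ and $t$ are nondecreasing, so that vertical segments are permitted. We call it a \emph{generalized solution} if $H\le6$, $\G$ has positive area, $\kappa\ge0$, and $U=0$ on $\Gamma$. The formulas of Section~\ref{sec:form} remain valid with $dt$ in place of $\ell'dx$. The slice of $\G$ at depth $t$ is an interval $(\xi(t),2\pi-\xi(t))$, with $\xi$ nondecreasing.

\begin{lemma}\label{lem:H}
Generalized solutions have $H<6$.
\end{lemma}

\begin{proof}
Suppose $H=6$, and let $\varphi=1-\xi/\pi$. Since $P\ge\tanh(t/2)$, \eqref{eq:c} gives $c\ge\int_0^6\varphi\,e^t/(e^t+1)\,dt$. At $\zeta=(\pi,-6)$ we have $|w-w'|\ge e^{-t'}-e^{-6}$. Hence
\[
 0=U(\pi,-6)\le\int_0^6\varphi\,\beta\,dt,\qquad
 \beta(t)=t-6+\frac6{e^t+1}+\log(1+e^{-t})-\log(1-e^{t-6}).
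\]
The last term of $\beta$ is increasing and has integral at most $\pi^2/6$. So for $0<\tau\le6$,
\[
 \frac1\tau\int_0^\tau\beta\,dt\le\frac\tau2-6+6\min\Big(\frac12,\frac{\log2}\tau\Big)+\log2+\frac{\pi^2}{36}<0,
\]
as one sees by treating $\tau\le3$ and $\tau\ge3$ separately. Since $\varphi\ge0$ is nonincreasing and not zero, $\int\varphi\beta<0$. This is a contradiction.
\end{proof}

\subsection{A lower bound for the velocity}

Let
\[
 g(\zeta,\zeta')=\log\frac{|1-\overline{w'}w|}{|w-w'|},\qquad q(g)=g\coth g-1 .
\]
Then $g/2\pi$ and $q(g)/2\pi$ are the Green functions of $-\Delta$ and $-\Delta+2/\sinh^2t$ on $\{y<0\}$. The second operator is obtained from the first by a Darboux transformation. We only need the identity
\begin{equation}\label{eq:darboux}
 (\partial_y+\coth t)\,g=(\partial_{t'}+\coth t')\,q(g).
\end{equation}
To check it, let $J=\coth g=(\cosh t\cosh t'-\cos(x-x'))/(\sinh t\sinh t')$. Then $q=Jg-1$, $J_t=\coth t'-J\coth t$ and $J_{t'}=\coth t-J\coth t'$. Both sides of \eqref{eq:darboux} equal $g\coth t+J_t/(J^2-1)$.

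\begin{proposition}\label{prop:key}
For a generalized solution, every $\zeta\in\Gamma$ other than the crest has positive depth, and
\begin{equation}\label{eq:key}
 U_y(\zeta)>\frac1{2\pi}\int_\T q\big(g(\zeta,\zeta(x'))\big)\,dx'>0 .
\end{equation}
Consequently $\Gamma$ is a graph, $\ell\in C^1(0,\pi]$, and $\ell'>0$ on $(0,\pi)$.
\end{proposition}

\begin{proof}
By \eqref{eq:grad}, $U_0(x):=U(x,0)$ is nondecreasing on $[0,\pi]$, and so nonnegative. Suppose $\Gamma^+$ contained $(x_0,0)$ with $x_0>0$. Then $0<\xi<\pi$ on a set of positive measure, so $U_x>0$ on $(0,\pi)\times\R$ and $U_0(x_0)>0$, which is false. We may thus fix $\zeta=(x,-t)\in\Gamma^+$ with $t>0$.

\emph{Step 1: an identity.} In $\{y<0\}$ we have $U=-ct+n+\frac1{2\pi}\int_\G g\,d\zeta'$, where $n=\frac1{2\pi}\int_\T P(x-x',t)U_0(x')\,dx'$. Put
\[
 \varepsilon=q'(t)=\coth t-\frac t{\sinh^2t},\qquad
 E=\varepsilon t-q(t)=1-\frac{t^2}{\sinh^2t}>0 .
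\]
Since $U(\zeta)=0$, we may compute $U_y(\zeta)$ as $(\partial_y+\coth t-\varepsilon)U$. We use $(\partial_y+\coth t)P=P^2$, and integrate \eqref{eq:darboux} over $0<t'<\ell(x')$. The result is
\begin{equation}\label{eq:identity}
 U_y(\zeta)-\frac1{2\pi}\int_\T q(g)\,dx'
 =B+E\Big(c-\frac1{2\pi}\int_\T\log\cosh\ell\,dx'\Big)+\frac1{2\pi}\int_\G\mathcal R\,d\zeta',
\end{equation}
where, with $P=P(x-x',t)$,
\[
 B=\frac1{2\pi}\int_\T P(P-\varepsilon)U_0\,dx',\qquad
 \mathcal R=\coth t'\,q(g)-\varepsilon g+E\tanh t' .
\]

The middle term on the right of \eqref{eq:identity} is positive. Indeed \eqref{eq:c} and $P(x',t')\ge\tanh(t'/2)$ give $c\ge\frac1{2\pi}\int\log\frac{1+e^\ell}2\,dx'$, and $\frac{1+e^\ell}2>\cosh\ell$ where $\ell>0$. Next, $q$ is convex, and $q(g)/g^2=2\sum_{k\ge1}(g^2+\pi^2k^2)^{-1}$ is decreasing. With $\tau=\tanh t'$ it follows that
\[
 q(g)\ge\tau^2q(g/\tau)\ge\tau\varepsilon g-\tau^2E,
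\]
so $\mathcal R\ge0$. It remains to show that $B+\frac1{2\pi}\int_\G\mathcal R\ge0$. Let $\overline U$ be the mean of $U_0$, and note that $\varepsilon\le\tanh t$.

\emph{Step 2: the case $x\ge\pi/2$.} By the maximum principle $n_x\ge0$ on $(0,\pi)$. Since $U_0$ is even,
\[
 n(\zeta)\ge n(\tfrac\pi2,-t)=\frac1{2\pi}\int_\T\frac{\sinh t\cosh t}{\cosh^2t-\sin^2x'}\,U_0\,dx'\ge\varepsilon\overline U .
\]
By Cauchy--Schwarz, $\overline U\cdot\frac1{2\pi}\int P^2U_0\ge n^2\ge\varepsilon\overline Un$. Hence $B\ge0$.

\emph{Step 3: the case $x<\pi/2$.} Since $P\ge\tanh(t/2)\ge\varepsilon/2$,
\[
 B\ge-\tanh\tfrac t2\,\big(\varepsilon-\tanh\tfrac t2\big)\overline U
 =-\frac{\tanh(t/2)(\sinh t-t)}{\sinh^2t}\,\overline U .
\]
We have $\overline U=\frac1{2\pi}\int_\G\log|1-w'|\,d\zeta'=\frac1\pi\int_0^H\sum_{k\ge1}k^{-2}e^{-kt'}\sin k\xi(t')\,dt'$. Using $\sum_kk^{-1}r^k\sin k\xi\le\arcsin r$, we find
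\[
 \overline U\le\frac1\pi\int_0^1\frac{\arcsin r}r\log\frac1r\,dr
 \le\frac1\pi\Big(1+\frac12\sum_{j\ge1}\frac1{(2j+1)^3}\Big)<0.33 .
\]
On the other hand, by monotonicity $\G$ contains the rectangle $x<x'<x+\pi$, $0<t'<t$. For $t'<t$ the mean of $g$ over this range of $x'$ is $t'$. By \eqref{eq:darboux}, the mean of $q(g)$ is then $q(t')\coth t$. Since $\int_0^tq(t')\coth t'\,dt'=t^2/2-q(t)$, we obtain
\[
 \frac1{2\pi}\int_\G\mathcal R
 \ge\frac12\Big(\frac{t^3}{2\sinh^2t}-q(t)\coth t+E\log\cosh t\Big)
 =\frac{F_1-(\log2-\log(1+e^{-2t}))F_2}{2\sinh^2t},
\]
where
\begin{equation}\label{eq:F123}
 F_1=\sinh t\cosh t-t-\tfrac12t^3,\qquad F_2=\sinh^2t-t^2,\qquad F_3=1+\cosh t+t\coth\tfrac t2 .
\end{equation}
As $\tanh(t/2)(\sinh t-t)=F_2/F_3$, it suffices to have
\[
 F_1/F_2\ge\log2-\log(1+e^{-2t})+0.66/F_3 .
\]
This is Lemma~\ref{lem:elem}, so \eqref{eq:key} holds.

Since $U=0$ and $U_y>0$ on $\Gamma$ away from the crest, there are no vertical segments. The last assertion follows from the implicit function theorem and \eqref{eq:grad}.
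\end{proof}

\subsection{The crest}

\begin{lemma}\label{lem:binf}
If a generalized solution has $\kappa=0$, then $b(\rho)\to\infty$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Otherwise $b(\rho)\to\beta\in(0,\infty)$. By Lemma~\ref{lem:exp} and elliptic estimates, $\rho^{-2}U(\rho\,\cdot)$ converges in $C^1_{\rm loc}$ along a sequence $\rho\to0$ to a function $U_\infty$. We may assume that $\Gamma^+/\rho$ converges to an unbounded monotone curve $\Gamma_\infty$, on which $U_\infty=0$. Convergence of the integral defining $b$ forces $x\,dt=0$ on $\Gamma_\infty$.

Split the integral for $U_x(\rho\zeta)/\rho$ in \eqref{eq:grad} at $|\zeta'|=L\rho$. The inner part tends to $0$, because $x\,dt=0$ in the limit. The outer part tends to $\beta x(1+O(1/L))$. Hence $\partial_xU_\infty=\beta x$. So $\Gamma_\infty$ contains no horizontal segment, and must be the negative $y$-axis. Then $\Delta U_\infty=-1$ almost everywhere, while $U_\infty=\beta x^2/2$ for $y<0$. This is impossible.
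\end{proof}

\section{Uniform bounds}\label{sec:bounds}

\begin{proposition}\label{prop:bounds}
There are $\mu_0,\kappa_0,\rho_0>0$ such that the following hold uniformly for admissible profiles with $\mu\le\mu_0$.
\begin{enumerate}[label=\rm(\alph*)]
\item $H<6$ and $\sigma\ge(\kappa+x)/C$ on $[0,\pi]$. Also $\ell\in C^1[0,\pi]$, and $0<\ell'\le C$ on $(0,\pi)$.
\item Suppose $\kappa\le\kappa_0$ and $0<|\zeta(x)|\le\rho_0$. With $b=b(|\zeta(x)|)$ and $\alpha=\kappa/b$,
\[
 \ell=\sqrt{x^2+\alpha^2}-\alpha+O\Big(\frac xb\Big),\qquad
 \sigma=\big(b+O(1)\big)\sqrt{x^2+\alpha^2},\qquad
 \ell'=\frac{x\,(1+O(1/b))}{\sqrt{x^2+\alpha^2}} .
\]
\item $b(\rho)=(1+o(1))\,T(\rho)/2\pi$ as $\rho\to0$, provided $\kappa\le\rho T(\rho)$.
\end{enumerate}
In particular, singular profiles satisfy $\sigma\asymp xT$ and $\ell'=1+O(1/T)$.
\end{proposition}

\begin{proof}
First, there is an absolute constant $b_0$ such that the formulas in (b) hold at every point of $\Gamma^+$ with $|\zeta|\le1$ and $b\ge b_0$. Indeed, Lemma~\ref{lem:exp} and $U=0$ give
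\[
 \ell^2+2\alpha\ell=x^2+O\big((x^2+\ell^2)/b\big).
\]
For large $b$ this implies $\ell\le2x$, and then the first formula. The other two follow from $\sigma=b(\ell+\alpha)+O(x)$, $u=bx+O(x)$ and $\ell'=u/\sigma$.

Now take any sequence of admissible profiles with $\mu_n\to0$. Along a subsequence, $c_n\to c$, the curves $\Gamma_n$ converge in the Hausdorff distance to a monotone curve $\Gamma$, and $U_n\to U$ in $C^1_{\rm loc}$. There are two cases.
\begin{itemize}
\item If $\G$ is a null set, then $U=cy$ for $y\le0$ and $\sigma_n\to c$ uniformly. Lemma~\ref{lem:basic} gives $\kappa=c>0$, and then $H=0$.
\item Otherwise $\Gamma$ is a generalized solution. Then $H<6$, and $U_y>0$ on $\Gamma$ away from the crest. If $\kappa=0$, then $b(\rho)>b_0$ for some $\rho>0$ by Lemma~\ref{lem:binf}.
\end{itemize}
Arguing by contradiction, we obtain $\mu_0,\kappa_0,\rho_0$ such that the following hold for $\mu\le\mu_0$. We have $H<6$. If $\kappa\le\kappa_0$, then $b(\rho_0)\ge b_0$. If $\kappa\ge\kappa_0$ or $|\zeta(x)|\ge\rho_0$, then $\sigma(x)\ge1/C$. This proves (b), and (a) follows using $\ell'=u/\sigma$.

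Where $\kappa\le|\zeta(x)|\le\rho_0$ we have $\alpha=O(x/b)$. So (b) and the definition of $b$ give
\[
 \frac{db}{dT}=\frac1{2\pi}\big(1+O(1/b)+O(x)\big)
\]
along $\Gamma$. Integration proves (c) for $\rho\ge\kappa$. If $\rho<\kappa\le\rho T(\rho)$, then $b(\rho)-b(\kappa)=O(\log T(\rho))$, and (c) follows again.
\end{proof}

\section{The linearized problem}\label{sec:lin}

\subsection{Function spaces and operators}

Let $\X$ be the space of Lipschitz functions on $[0,\pi]$ with $f(0)=0$, normed by $\|f'\|_\infty$. Let $\K\subset\R\times\X$ be the set of pairs $(\mu,\ell)$ coming from singular profiles with $\mu\le\mu_0$. By Proposition~\ref{prop:bounds}, the derivatives $\ell'=u/\sigma$ are equicontinuous on $[0,\pi]$, so $\K$ is compact.

For $(\mu,\ell)$ near $\K$ we define $c=c(\mu,\ell)$ by \eqref{eq:c} with $\kappa=0$. Then $\sigma=\N1$. We set
\[
 \F(\mu,\ell)=\frac{(e^{\mu\ell}F)'}{xT}=\frac{e^{\mu\ell}(u-\sigma\ell')}{xT},
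\]
which vanishes exactly when $F$ does.

Write $r(x)=|1-w(x)|\asymp x$, where $w(x)=e^{-\ell(x)+ix}$. Let $N^+(x,x')$ be the sum of $N(\zeta(x),\zeta(\pm x'))$ over both signs. Taylor expansion gives, for $x,x'\in(0,\pi]$,
\begin{equation}\label{eq:kernel}
 N^+(x,x')=\begin{cases}
 \frac1\pi\,\ell(x)\Re\frac1{1-w(x')}+O(x^2/x'^2),& x'\ge2x,\\[2pt]
 \frac1\pi\log\big(r(x')/r(x)\big)+O(x'/x),& x'\le x/2,\\[2pt]
 O\big(1+\big|\log|1-x'/x|\big|\big),&\text{otherwise}.
 \end{cases}
\end{equation}
Similarly $\No=O\big(\log\frac{x+x'}{|x-x'|}\big)$ on $\Gamma$, and
\[
 \No=\frac{xx'}{\pi(x'^2+\ell(x')^2)}+O\Big(x+\frac{x^2}{x'^2}\Big)\qquad\text{for }x'\ge2x .
\]

These kernels can be written using $|w-w'|^2=2e^{-t-t'}(\cosh(t-t')-\cos(x-x'))$. If $\ell$ is complex with $\|\Im\ell'\|_\infty$ small, the real part and the modulus of the last bracket are both comparable to the squared distance between $x$ and $x'$ in $\T$. So the kernels extend holomorphically to a complex neighborhood of $\K$, and the same estimates hold there. In particular $|\sigma|+|u|\le CxT$. Thus $\F$, with values in $L^\infty(0,\pi)$, and $c$ are bounded and holomorphic on this neighborhood. By Cauchy's estimates we still have $\sigma\asymp xT$ for real $(\mu,\ell)$ near $\K$. Differentiating \eqref{eq:U} gives
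\begin{equation}\label{eq:DF}
 D_\ell(e^{\mu\ell}F)f=e^{\mu\ell}\big(\N f-\sigma f+\lambda(-\ell)\,D_\ell c\,f\big).
\end{equation}

\begin{lemma}\label{lem:fredholm}
At points of $\K$, the operator $D_\ell\F\colon\X\to L^\infty$ is Fredholm of index $0$.
\end{lemma}

\begin{proof}
Let $\beta(x)=\frac1\pi\int_x^\pi\ell(x')(x'^2+\ell(x')^2)^{-1}dx'$. The kernel estimates give $\sigma=\ell\beta+O(x)$ and $u=x\beta+O(x)$ on the complex neighborhood. For the second formula we use that $(x\ell'-\ell)/(x^2+\ell^2)$ is the derivative of the bounded function $\arctan(\ell/x)$. Hence
\[
 \F=\frac{(x-\ell\ell')\beta}{xT}+O(1/T).
\]
By Cauchy's estimates this can be differentiated in $\ell$, and $|D_\ell\beta\,f|\le CT\|f\|_\X$. At a point of $\K$ we have $\ell'\to1$ and $\beta/T\to1/2\pi$ as $x\to0$. Therefore
\[
 D_\ell\F\,f=-\frac{e^{\mu\ell}\sigma}{xT}\Big(f'+\frac fx\Big)+\mathcal Ef,
 \qquad |\mathcal Ef(x)|\le o(1)\|f\|_\X\ \text{ as }x\to0 .
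\]
On an interval $[x_1,\pi]$, the operator $\mathcal E$ consists of an integral operator with logarithmic kernel acting on $f'$, and of terms bounded by $C\|f\|_{C^{1/2}}$. So $\mathcal E$ is compact. Finally $f\mapsto f'+f/x$ is an isomorphism $\X\to L^\infty$, with inverse $\varphi\mapsto x^{-1}\int_0^xx'\varphi(x')\,dx'$.
\end{proof}

Let $E_\gamma$ be the space of continuous functions on $(0,\pi]$ with $\sup x^{-\gamma}|f|<\infty$. Let $\N^*$ be defined like $\N$, with the two arguments of $N$ exchanged. It is the transpose of $\N$ for the pairing
\[
 \langle f,v\rangle=\int_0^\pi fv\,e^{-\mu\ell}\,dx .
\]
By \eqref{eq:kernel}, $\N$ maps $E_{-1/2}$ to $E_{1/2}$, and $\N^*$ maps $E_{-5/4}$ to $E_{-1/4}$. Division by $\sigma\asymp xT$ gains a factor $1/T$ at the origin, and away from the origin these operators are smoothing. So $\sigma^{-1}\N$ is compact on $E_{-1/2}$ and $\sigma^{-1}\N^*$ is compact on $E_{-5/4}$. By Cauchy's estimates both depend continuously on $(\mu,\ell)$ in operator norm.

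\subsection{A weighted inequality}

Introduce the M\"obius coordinate
\[
 Z=Y+iX=\frac{1+w}{1-w},\qquad Y=P(x,t),\qquad X=\frac{\sin x}{\cosh t-\cos x}.
\]
In this coordinate $2\pi N=\log|Z+1|-\log|Z-Z'|$ and $g=\log(|Z+\overline{Z'}|/|Z-Z'|)$.

\begin{lemma}\label{lem:weighted}
Let $\nu$ be a real measure with compact support in $\{Y>0\}$, even in $X$, such that $|\nu|$ has finite logarithmic energy. Put $\nu_0=\int d\nu$ and $\nu_1=\int Y\,d\nu$. Then
\begin{align*}
 2\pi\iint|Z|^2N\,d\nu\,d\nu'
 &\le\iint\big(-XX'\log|Z-Z'|+YY'q(g)\big)\,d\nu\,d\nu'\\
 &\qquad+\nu_1^2-\tfrac12(\nu_1-\nu_0)^2+\nu_0\int\log|1-w|\,d\nu .
\end{align*}
\end{lemma}

\begin{proof}
Let $S(Z,Z')=\frac12\big((X-X')^2+Y^2+Y'^2\big)\log|Z+\overline{Z'}|$. Since $2YY'\coth g=(X-X')^2+Y^2+Y'^2$, we have
\[
 -\tfrac12(|Z|^2+|Z'|^2)\log|Z-Z'|=-XX'\log|Z-Z'|+YY'q(g)+YY'-S .
\]
Let $\tilde\nu=\nu-\nu_0\delta_1$. Using $S(Z,1)=\frac12(|Z|^2+1)\log|Z+1|$ and $|Z+1|=2/|1-w|$, we find
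\[
 -\iint S\,d\nu\,d\nu'+\nu_0\int|Z|^2\log|Z+1|\,d\nu
 =-\iint S\,d\tilde\nu\,d\tilde\nu'+\nu_0\int\log|1-w|\,d\nu .
\]
So it suffices to prove $\iint S\,d\tilde\nu\,d\tilde\nu'\ge\frac12(\int Y\,d\tilde\nu)^2$. Consider
\[
 I(p)=\int_0^\infty k^{p-3}\Big|\int(1+kY)e^{-kY+ikX}\,d\tilde\nu\Big|^2dk .
\]
Since $\int d\tilde\nu=\int X\,d\tilde\nu=0$, the inner integral is $O(k^2)$ as $k\to0$. So $I$ is analytic for $\Re p>-2$. Let $\eta=Y+Y'-i(X-X')$, and let $\Gamma_{\!\rm E}$ be Euler's Gamma function. For $p>2$ we can integrate term by term, which gives
\[
 I(p)=\Gamma_{\!\rm E}(p)\iint\Re\Big\{\eta^{-p}\Big[\frac{\eta^2}{(p-1)(p-2)}+\frac{\eta\Re\eta}{p-1}+YY'\Big]\Big\}\,d\tilde\nu\,d\tilde\nu' .
\]
This formula extends by analytic continuation. Near $p=0$ the square bracket equals
\[
 -\tfrac12\big((X-X')^2+Y^2+Y'^2\big)+p\big(\tfrac34\eta^2-\eta\Re\eta\big)+O(p^2),
\]
and its first term integrates to zero. Letting $p\to0$ yields
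\[
 0\le I(0)=\iint S\,d\tilde\nu\,d\tilde\nu'-\frac12\Big(\int Y\,d\tilde\nu\Big)^2. \qedhere
\]
\end{proof}

\subsection{The kernel}

The constant function solves $\sigma f=\N f$. It corresponds to dilating the patch.

\begin{theorem}\label{thm:kernel}
After decreasing $\mu_0$, the following holds for all $(\mu,\ell)$ near $\K$. The only solutions $f\in E_{-1/2}$ of $\sigma f=\N f$ are the constants.
\end{theorem}

\begin{proof}
The dimension of the kernel of the identity minus a compact operator is upper semicontinuous, and $\K$ is compact. So it suffices to treat $(0,\ell)\in\K$. Let $f\in E_{-1/2}$ be a solution.

\emph{Step 1: regularity.} Let $d(f)=\frac1{2\pi}\int_\T f\,\Re\frac1{1-w(x)}\,dx$, and let $\widetilde\N f=\N f-d(f)\ell$. By \eqref{eq:kernel}, $\widetilde\N$ maps $E_{1/2}$ to $E_{3/2}$. Let $\N_1$ and $\widetilde\N_1$ be the restrictions of $\N$ and $\widetilde\N$ to functions on $(0,x_1]$. For small $x_1$, the operator $\sigma^{-1}\N_1$ is a contraction on $E_{-1/2}$, and $\sigma^{-1}\widetilde\N_1$ is a contraction on $E_{1/2}$. Let $e\in E_{-1/2}$ solve $(\sigma-\N_1)e=\ell$ on $(0,x_1]$.

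On this interval, $(\sigma-\N_1)f$ is a multiple of $\ell$ plus a term $\varphi=O(x^2)$. Solve $(\sigma-\widetilde\N_1)\tilde f=\varphi$ with $\tilde f\in E_{1/2}$. Then $(\sigma-\N_1)(f-\tilde f)$ is a multiple of $\ell$, so $f-\tilde f$ is a multiple of $e$. The same applies to the solution $1$, and in that case the multiple is nonzero because $1\notin E_{1/2}$. So after subtracting a constant we may assume $f\in E_{1/2}$. Then $d(f)\ell=\sigma f-\widetilde\N f=o(x)$, which forces $d(f)=0$.

\emph{Step 2: the finite rank terms.} Let $\nu$ be the measure $f\,dx$ on $\Gamma$. The condition $d(f)=0$ says that $\nu_1=-\nu_0$. Put $c_+=\frac1{2\pi}\int_\T\log r\,dx\le\log2$. Then
\[
 \int_\T N(\zeta(x),\zeta(x'))\,dx=\sigma(x')-c_++\log r(x').
\]
Integrating $\sigma f=\N f$ over $\T$ therefore gives $\int\log|1-w|\,d\nu=c_+\nu_0$. So the last three terms in Lemma~\ref{lem:weighted} add up to $(c_+-1)\nu_0^2\le0$.

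\emph{Step 3: conclusion.} Apply Lemma~\ref{lem:weighted} to $\nu$ cut off near the crest, and remove the cutoff. All the integrals converge absolutely, since $|Z|\le C/x$ and $|f|\le Cx^{1/2}$. Using the equation and the oddness of $Xf$, we get
\[
 \int_\T\sigma|Z|^2f^2\,dx
 \le2\int_0^\pi\!\!\int_0^\pi\No\,(Xf)(x)(Xf)(x')\,dx\,dx'
 +\frac1{2\pi}\iint_{\T^2}q(g)\,(Yf)(x)(Yf)(x')\,dx\,dx' .
\]
Both kernels are positive and symmetric, so Schur's test applies. For the first term we use the positive function $\ell'$, which satisfies $\int_0^\pi\No\,\ell'\,dx'=\sigma\ell'$. This bounds the term by $\int_\T\sigma X^2f^2$. For the second term we use the constant function. By Proposition~\ref{prop:key}, this term is strictly less than $\int_\T\sigma Y^2f^2$ unless $f=0$. Since $|Z|^2=X^2+Y^2$, we conclude that $f=0$.
\end{proof}

\section{Finiteness and convergence}\label{sec:conv}

From now on we fix $m\ge m_0:=\lceil2/\mu_0\rceil$, and drop $\mu=2/m$ from the notation.

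Let $\ell_*$ be a singular profile, and let $c_*=c(\ell_*)$. We use the Fredholm alternative for a pair of compact operators that are adjoint under a nondegenerate bilinear form \cite[Chapter~4]{kress}, here the form $\langle\sigma f,v\rangle$ on $E_{-1/2}\times E_{-5/4}$. Together with Theorem~\ref{thm:kernel}, it shows that for $\ell$ near $\ell_*$ the solutions $v\in E_{-5/4}$ of
\begin{equation}\label{eq:adj}
 \sigma v=\N^*v
\end{equation}
form a line. Moreover $\langle\sigma f-\N f,v\rangle=0$ for every $f\in E_{-1/2}$. Fix $\chi\in C_c^\infty(0,\pi)$ such that $\langle e^{-\mu\ell}\chi,v\rangle\ne0$ at $\ell_*$. We normalize $v$ by
\[
 \langle e^{-\mu\ell}\chi,v\rangle=1 .
\]
Then $v\in E_{-5/4}$ depends continuously on $\ell$.

\begin{lemma}[Local structure]\label{lem:local}
There are analytic maps $c\mapsto\ell^c\in\X$ and $c\mapsto\Phi(c)\in\R$, defined near $c_*$, with $\ell^{c_*}=\ell_*$, $\Phi(c_*)=0$ and $c(\ell^c)=c$, such that $\ell=\ell^c$ satisfies
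\[
 F=\Phi(c)\,e^{-\mu\ell}\chi .
\]
The singular profiles near $\ell_*$ in $\X$ are exactly the $\ell^c$ with $\Phi(c)=0$.
\end{lemma}

\begin{proof}
Consider the map $(\ell,\varphi)\mapsto(\F(\ell)-\varphi\chi'/(xT),\,c(\ell))$ from $\X\times\R$ to $L^\infty\times\R$. By Lemma~\ref{lem:fredholm}, its derivative at $(\ell_*,0)$ is Fredholm of index $0$. By \eqref{eq:DF}, an element $(f,\varphi)$ of the kernel satisfies $\N f-\sigma f=\varphi e^{-\mu\ell}\chi$. Pairing with $v$ gives $\varphi=0$. Then $f$ is constant by Theorem~\ref{thm:kernel}, and $f(0)=0$ gives $f=0$. The analytic inverse function theorem now provides $\ell^c$ and $\Phi$, and shows that every nearby singular profile is of the stated form.

Conversely, suppose $\Phi(c)=0$. We must show that $\ell=\ell^c$ is nondecreasing. Given $\delta>0$, we have $\ell'>0$ on $(0,\pi-\delta)$ when $c$ is close to $c_*$. From $\sigma\ell'=u$ and $\No>0$, the negative part of $\ell'$ satisfies
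\[
 \|(\ell')_-\|_\infty\le C\delta\log(1/\delta)\,\|(\ell')_-\|_\infty .
\]
For small $\delta$ it therefore vanishes. Finally $H<6$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The patches in question are the singular profiles with $\mu=2/m$. They form a compact subset of $\X$, and so do its non-isolated points. If there is a non-isolated point, choose one, $\ell_*$, for which $c$ is maximal. The zeros of $\Phi$ accumulate at $c_*$, so $\Phi\equiv0$. Then every $\ell^c$ is a non-isolated singular profile, including those with $c>c_*$. This is a contradiction, so the set is finite.

Since $R'/R=-\ell'$, the properties in Theorem~\ref{thm:main}(b) follow from Proposition~\ref{prop:bounds}.
\end{proof}

It follows that in Lemma~\ref{lem:local}, \emph{$c_*$ is always an isolated zero of $\Phi$}.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(a)} and {\rm(b)}]
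Let $(c_s,\ell_s)$ be the profiles along $\cm$. The height $\ell_s(\pi)$ is continuous and starts at $0$. By Proposition~\ref{prop:bounds}(a) it cannot reach $6$. So these profiles are admissible for all $s>0$, and they are uniformly Lipschitz. By \eqref{eq:hmw} and $\sigma\ge\kappa/C$, we have $0<\kappa_s\to0$.

Let $\ell$ be a uniform limit point of $\ell_s$ as $s\to\infty$. It solves $F\equiv0$ with $\kappa=0$. It is not zero, since otherwise $\sigma_s\to0$ uniformly along a sequence, contrary to Lemma~\ref{lem:basic}. Hence $\ell$ is a singular profile. The set of limit points of a continuous precompact path is connected, and by Theorem~\ref{thm:finite} it is finite. So it consists of one profile $\ell_*$. Then $c_s\to c_*$ by \eqref{eq:c}.
\end{proof}

\section{Oscillation of the angular velocity}\label{sec:osc}

Let $\ell_*$ be the limit just found, and let $\ell^c$ and $\Phi$ be as in Lemma~\ref{lem:local}. We show that $\Phi(c_s)$ changes sign infinitely often. All estimates are uniform for $c$ near $c_*$.

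\subsection{The adjoint solution}

Let $v$ be the normalized solution of \eqref{eq:adj} for $\ell=\ell^c$. Put $\tilde v=e^{-\mu\ell}v$ and
\[
 M(x)=\int_x^\pi\tilde v\,dx',\qquad
 W(x)=\frac1\pi\int_x^\pi\log\frac{r(x)}{r(x')}\,\tilde v(x')\,dx' .
\]

\begin{lemma}\label{lem:osc}
There are $\Lambda,x_2>0$ such that $W+i\Lambda M=Ae^{i\vartheta}$ on $(0,x_2]$, with $A>0$ and $\vartheta$ continuous in $(c,x)$, and
\[
 |xA'|\le A/4,\qquad xT|v|\le CA .
\]
Moreover $\vartheta\to+\infty$ as $x\to0$, uniformly in $c$.
\end{lemma}

\begin{proof}
Let $A=|W+i\Lambda M|$, with $\Lambda$ to be chosen. Put
\[
 \omega(x,x')=\min(x/x',x'/x)^{1/2},\qquad V=xT|v|,\qquad V^*(x)=\sup_{x'}\omega(x,x')V(x').
\]
The function $V^*$ is finite since $v\in E_{-5/4}$. By \eqref{eq:adj} and \eqref{eq:kernel},
\begin{equation}\label{eq:vW}
 |\sigma v-W|\le CV^*/T .
\end{equation}
Hence $V\le CA+\frac12V^*$ on $(0,x_1]$ if $x_1$ is small. Taking suprema gives $V^*\le C\hat A$ there, where
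\[
 \hat A(x)=\max\Big(\sup_{x'\le x_1}\omega(x,x')A(x'),\ C_1x^{1/2}\Big).
\]
Here $C$ does not depend on $x_1$ or $\Lambda$. The constant $C_1$ does, and we take it so large that $A(x_1)\le C_1x_1^{1/2}$. From \eqref{eq:vW},
\begin{equation}\label{eq:ode}
 xW'=\frac{xr'}{\pi r}\,M,\qquad
 xM'=-\frac{xe^{-\mu\ell}}\sigma\,W+O(\hat A/T^2).
\end{equation}
On $(0,x_1]$ we have $xr'/r\asymp1$ and $x/\sigma\asymp1/T$. Choosing $\Lambda$ large and then $x_1$ small, we obtain $|xA'|\le\hat A/4$.

We claim that $\hat A=\max(A,C_1x^{1/2})$. If this fails at $x$, then $\hat A(x)=\omega(x,x')A(x')$ for some $x'\ne x$. The supremum is attained because $A=O(x^{-1/4})$, and $x'<x_1$ by the choice of $C_1$. Since $\hat A(x)\ge\omega(x,x')\hat A(x')$, we have $\hat A(x')=A(x')$. So the logarithmic derivative of $A$ near $x'$ is at most $\frac14+o(1)$ in size, with respect to $\log x'$. That of $\omega(x,\cdot)$ is $\pm\frac12$. The product cannot then have a maximum at $x'$, and the claim follows.

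Suppose that for $c=c_*$ we had $A\le C_1x^{1/2}$ on all of $(0,x_1]$. Then $v\in E_{-1/2}$, and \eqref{eq:adj} can be written as
\[
 \sigma v-\N v=\frac1\pi\int_0^\pi\big(\log r(x)-\log r(x')\big)\tilde v(x')\,dx' .
\]
The left side tends to $0$ as $x\to0$. So $\int\tilde v=0$, and the right side vanishes identically. By Theorem~\ref{thm:kernel}, $v$ is constant, and hence zero. This contradicts its normalization.

Therefore $A(x_2)>C_1x_2^{1/2}$ for some $x_2\le x_1$, first for $c=c_*$ and then for nearby $c$. As long as $A>C_1x^{1/2}$ we have $\hat A=A$ and $|xA'|\le A/4$. So this inequality persists for all $x\le x_2$, which proves the two bounds.

Finally \eqref{eq:ode} gives
\[
 x\vartheta'=\frac{\Lambda(W\,xM'-M\,xW')}{A^2}\le-\frac1{CT}+\frac C{T^2}.
\]
Since $\int_0dx/(xT)=\infty$ and $\int_0dx/(xT^2)<\infty$, we get $\vartheta\to+\infty$ uniformly.
\end{proof}

\subsection{Comparison of the two profiles}

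For large $s$ we write $\kappa=\kappa_s$, $\Phi=\Phi(c_s)$ and
\[
 a=2\pi\kappa/T(\kappa),\qquad \ell_0=\ell^{c_s},\qquad h=\ell_0(\pi)-\ell_s(\pi),\qquad
 \ell_1=\ell_s+h,\qquad f=\ell_1-\ell_0 .
\]
Then $a,h,\Phi\to0$, the function $f$ tends to $0$ uniformly with bounded Lipschitz constant, and $f(\pi)=0$. In this section $U_0,\sigma_0,\N_0,F_0$ are the objects associated with $\ell_0$, so that $F_0=\Phi e^{-\mu\ell_0}\chi$. Let $U_s$ be the stream function of $\ell_s$, and put
\[
 U_1(x,y)=e^{-\mu h}U_s(x,y+h).
\]
This is the stream function of a dilated patch, and it vanishes on $y=-\ell_1(x)$.

Since $U_0$ and $U_1$ have the same value of $c$, their difference is bounded as $y\to-\infty$ and $O(y)$ as $y\to+\infty$. Therefore
\[
 (U_1-U_0)(\zeta)=U_1(0)+\int_\T\int_{\ell_0(x')}^{\ell_1(x')}e^{-\mu t'}N(\zeta,\zeta')\,dt'\,dx' .
\]
Evaluate this at $\zeta=(x,-\ell_1(x))$, and call the resulting double integral $\overline\N f(x)$. Let $\overline\sigma(x)$ be the mean of $\partial_yU_0$ on the vertical segment between the two curves. We obtain the exact equation
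\begin{equation}\label{eq:exact}
 \overline\sigma f-\overline\N f=U_1(0)+F_0 .
\end{equation}

\begin{lemma}\label{lem:compare}
As $s\to\infty$,
\[
 |f|\le Ca^{3/2}(x+a)^{-1/2},\qquad |\Phi|\le Ca^{3/2},\qquad
 U_1(0)=(1+o(1))\frac{a^2T(a)}{4\pi}.
\]
\end{lemma}

\begin{proof}
Let $a_*=a+|h|$ and $\mathcal M=|\Phi|+\sup(x+a_*)^{1/2}|f|$. We first show that $\mathcal M\le Ca_*^{3/2}$.

By Lemma~\ref{lem:exp}, $|U_1(0)|\le Ca_*^2T(a_*)$. Fix $L$ large and $x_1$ small. For $x\le La_*$ we have $|f|\le Ca_*$, because $f(0)=h$. For $La_*\le x\le x_1$, Proposition~\ref{prop:bounds} shows that $\ell_0$ and $\ell_1$ lie in $[x/2,2x]$. In this range Lemma~\ref{lem:exp} gives $\overline\sigma\ge xT/C$. The kernel of $\overline\N$ is $O(x/|x'|)$ for $|x'|\ge2x$, and is logarithmic for $|x'|\le2x$. Hence $|\overline\N f|\le C\mathcal Mx^{1/2}$. So \eqref{eq:exact} yields
\begin{equation}\label{eq:near}
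 \sup_{x\le x_1}(x+a_*)^{1/2}|f|\le Ca_*^{3/2}+C\mathcal M/T(x_1)\le Ca_*^{3/2}+\tfrac12\mathcal M .
\end{equation}

Suppose that $\mathcal M/a_*^{3/2}\to\infty$ along a sequence. By \eqref{eq:exact}, the functions $f/\mathcal M$ are equicontinuous on compact subsets of $(0,\pi]$. Along a subsequence, $(f,\Phi)/\mathcal M$ converges to a pair $(f_\infty,\varphi)$ with $f_\infty\in E_{-1/2}$, $f_\infty(\pi)=0$ and
\[
 \sigma f_\infty-\N f_\infty=\varphi e^{-\mu\ell_*}\chi
\]
at the profile $\ell_*$. Pairing with $v$ gives $\varphi=0$, and then $f_\infty=0$ by Theorem~\ref{thm:kernel}. With \eqref{eq:near} this gives $\mathcal M\le(\frac12+o(1))\mathcal M$, a contradiction. Thus $\mathcal M\le Ca_*^{3/2}$.

Next we evaluate $f$ at $x=L'a_*$, for any fixed large $L'$. There $\ell_0=x+o(a_*)$. By Proposition~\ref{prop:bounds}(b,c), $\alpha=a+o(a_*)$ and $\ell_s=x-a+O(a_*/L')+o(a_*)$. So
\[
 f(L'a_*)=h-a+O(a_*/L')+o(a_*).
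\]
But also $|f(L'a_*)|\le Ca_*L'^{-1/2}$. Since $L'$ is arbitrary, $h=a+o(a)$. This proves the first two bounds.

Finally, Lemma~\ref{lem:exp} gives $U_s(0,h)=\kappa h-\frac12b(h)h^2+O(h^2)$. Here $\kappa\sim aT(a)/2\pi$ and $b(h)\sim T(a)/2\pi$, which proves the last formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(c)}

We first replace the operator in \eqref{eq:exact} by $\sigma_0-\N_0$. We claim that for $x\ge a$,
\begin{equation}\label{eq:approx}
 \sigma_0f-\N_0f=e_0+F_0+\mathcal E,\qquad
 |\mathcal E|\le Ca^2T(a)\,(a/x)^{1/2},
\end{equation}
where $e_0=U_1(0)+O(a^2)$ is a constant. Write $\bar f=a^{3/2}(x+a)^{-1/2}$, so that $|f|\le C\bar f$.

Since $\nabla U_0$ is log-Lipschitz and $\partial_yU_0=\sigma_0+\mu F_0$ on the curve $y=-\ell_0$,
\[
 |(\overline\sigma-\sigma_0)f|\le CT(a)\bar f^2+Ca^{3/2}\bar f .
\]
This is within the bound for $\mathcal E$.

In $\overline\N f-\N_0f$ we treat the two logarithms in $N$ separately. The term $\log|1-w'|$ contributes a constant, of size at most
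\[
 C\int_0^\pi\bar f\log\big(1+\bar f/x'\big)\,dx'+C\int_0^\pi\bar f^2T\,dx'\le Ca^2 .
\]
The term $\log|w-w'|$ contributes at most
\[
 C\int_0^\pi\bar f(x')\log\Big(1+\frac{\bar f(x)+\bar f(x')}{|x-x'|}\Big)dx'+Ca^3T(a)^2 ,
\]
where the last term accounts for the variation of $e^{-\mu t'}$. Splitting the integral at $x/2$ and $2x$ bounds it by $Ca^3x^{-1}\log(2x/a)$. This proves \eqref{eq:approx}.

For $x\le a$ we use only $\|f\|_\infty\le Ca$, which gives $|\sigma_0f-\N_0f|\le Ca\,xT$.

Now take $v,M,A,\vartheta$ from Lemma~\ref{lem:osc}, with $c=c_s$. That lemma gives
\[
 |v(x)|\le\frac{CA(a)}{xT(x)}\max(x/a,a/x)^{1/4}\qquad\text{for }0<x\le\pi .
\]
We insert these estimates in $\langle\sigma_0f-\N_0f,v\rangle=0$. The interval $(0,a)$ contributes $O(a^2A(a))$. So does $\mathcal E$, because $T(a)/T(x)\le1+\log(x/a)$ for $x\ge a$. The constant $e_0$ contributes $e_0M(a)$, and $F_0$ contributes $\Phi$ by the normalization of $v$. Thus
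\begin{equation}\label{eq:Phi}
 \Phi(c_s)=-(1+o(1))\,\frac{a^2T(a)}{4\pi}\,M(a)+O\big(a^2A(a)\big).
\end{equation}

The angle $\vartheta(a)$ is a continuous function of $s$, and it tends to $+\infty$. So for all large $n$ there are $s_n\to\infty$ at which it equals $\pi/2+n\pi$. At these points $M(a)=(-1)^nA(a)/\Lambda$. Since $T(a)\to\infty$, the first term in \eqref{eq:Phi} dominates, and $\Phi(c_{s_n})$ has the sign $(-1)^{n+1}$.

Finally, $c_*$ is an isolated zero of $\Phi$, so $\Phi$ has constant sign on each side of $c_*$. Hence $c_{s_n}-c_*$ alternates in sign, and so does $\Omega_{s_n}-\Omega_*=(c_*-c_{s_n})/m$. \qed

\appendix
\section{An elementary inequality}\label{sec:app}

\begin{lemma}\label{lem:elem}
The functions in \eqref{eq:F123} satisfy, for all $t>0$,
\[
 F_1/F_2\ge0.78\ge\log2-\log(1+e^{-2t})+0.66/F_3 .
\]
\end{lemma}

\begin{proof}
We have $F_1=\sum_{n\ge1}a_nt^{2n+1}$ and $F_2=\sum_{n\ge2}b_nt^{2n}$. Here $a_1=1/6$, and for $n\ge2$,
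\[
 a_n=\frac{4^n}{(2n+1)!},\qquad b_n=\frac{2^{2n-1}}{(2n)!}.
\]
The ratio $k_n=b_n^2/(a_{n-1}a_n)$ equals $5$ for $n=2$, and $1+\frac1{2n}$ for $n\ge3$. Let $\theta_1=0$, $\theta_2=0.761$, $\theta_3=0.743$, $\theta_4=2/3$, and $\theta_n=0.51$ for $n\ge5$. Then $4(1-\theta_{n-1})\theta_n\ge0.78^2k_n$ for every $n\ge2$. By the arithmetic--geometric mean inequality,
\[
 0.78\,b_nt^{2n}\le(1-\theta_{n-1})a_{n-1}t^{2n-1}+\theta_na_nt^{2n+1}.
\]
Summing over $n$ proves the first inequality.

The second inequality says that $F_3F_4\ge0.66$, where $F_4=0.78-\log2+\log(1+e^{-2t})$. The function $F_3$ is increasing and $F_4$ is decreasing. Evaluating them at endpoints gives the following lower bounds.
\[
\begin{array}{c|cccccc}
 t&(0,1.2]&[1.2,1.5]&[1.5,1.75]&[1.75,2]&[2,2.5]&[2.5,\infty)\\\hline
 F_3&4&5.04&5.71&6.45&7.38&10\\
 F_4&0.173&0.135&0.116&0.104&0.093&0.086
\end{array}
\]
In each column the product exceeds $0.66$.
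\end{proof}

\end{document}
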